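# The Eyring–Kramers law for Ising dynamics on random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $1+o(1)$, the metastable crossover time and the relaxation time of Ising Glauber dynamics on a random $d$-regular graph at fixed temperature. The result holds for every $d\ge3$, every inverse temperature strictly between the uniqueness and Kesten–Stigum thresholds, and every field at which the tree has two phases. The exponent is the annealed free energy barrier. The prefactor involves a dynamical instability exponent on the tree and an explicit function of the short cycle counts. At zero field, the annealed exponent is correct exactly up to the Kesten–Stigum threshold.

## 1. Introduction

### 1.1 The model

Fix $d\ge3$, $\beta>0$ and $B\ge0$, and put $b=d-1$ and $\theta=\tanh\beta$. Let $G$ be a uniform simple $d$-regular graph on $n$ vertices. For $\sigma\in\Omega=\{\pm1\}^n$ set
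$$w(\sigma)=\exp\Big(\beta\sum_{uv\in E}\sigma_u\sigma_v+B\sum_v\sigma_v\Big),\qquad Z=\sum_\sigma w(\sigma),\qquad \mu=w/Z,\qquad m(\sigma)=\frac1n\sum_v\sigma_v .$$
Let $\sigma^v$ be $\sigma$ flipped at $v$, and let $\nabla_vf=f(\sigma^v)-f(\sigma)$. The Glauber dynamics $X_t$ has semigroup $P_t$ and generator
$$Lf=\sum_vc_v\nabla_vf,\qquad c_v=\tfrac12\Big(1-\sigma_v\tanh\big(B+\beta\sum_{u\sim v}\sigma_u\big)\Big).$$
Write $t_{\rm rel}$ for the inverse spectral gap, $t_{\rm mix}(\varepsilon)$ for the total variation mixing time, and $t_{\rm mix}=t_{\rm mix}(1/4)$.

Let $\ell(y)=\operatorname{artanh}(\theta\tanh y)$, so that $0<\ell'\le\theta$. On the $d$-regular tree $\mathbb T$ with root $o$, let $\nu_y$ be the invariant Markov chain with edge law proportional to $e^{\beta st+y(s+t)}$. It has magnetization $\mathsf m(y)=\tanh(y+\ell(y))$ and correlation $\ell'(y)^j$ at distance $j$. It is a Gibbs measure for the field $y-b\ell(y)$.

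The annealed (Bethe) free energy at $m=\mathsf m(y)$ is
$$\phi(m)=\tfrac d2\log\big(2e^\beta\cosh2y+2e^{-\beta}\big)+(B-yd)m-bH\big(\tfrac{1+m}2,\tfrac{1-m}2\big),$$
where $H$ is entropy. It satisfies
$$\phi'(m)=B-y+b\ell(y),\qquad \phi''(m)=\frac{b\ell'(y)-1}{(1-m^2)(1+\ell'(y))}.\tag{1}$$

Suppose $b\theta>1$ and $B<B_c:=\max_{y\ge0}(b\ell(y)-y)$. Then $y=B+b\ell(y)$ has three solutions $y_-<y_*<y_+$. Put
$$m_i=\mathsf m(y_i),\qquad \theta_i=\ell'(y_i),\qquad \nu_*=\nu_{y_*},\qquad \Delta=\phi(m_-)-\phi(m_*)>0 .$$
We have $b\theta_*>1>b\theta_\pm$. Also $\phi(m_+)\ge\phi(m_-)$, strictly if $B>0$.

### 1.2 Previous results

Can, van der Hofstad and Kumagai [CHK] found the exponential rate of the mixing time for the annealed model, which is essentially one-dimensional. On the random graph itself they proved exponential lower bounds, and showed that the two rates differ for large $\beta$. The rate and the prefactor on the random graph remained open. A recent numerical study is [CRZ].

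Gheissari, Perkins and Yap [GPY], extending [KPPY], proved that $\phi$ is the quenched free energy at every magnetization when $b\theta^2<1$. They conjectured that this fails at $m=0$ when $b\theta^2>1$. Using the Kawasaki estimate of [BBD], they also showed that for $B=0$ and $\beta<1/(8\sqrt b)$ the magnetization is the only exponential bottleneck. This approach gives access to the exponent, with error $e^{o(n)}$, in a window that is nonempty only for $d\ge66$. The results of [GSS, PaS] concern mixing within one phase.

Sharp prefactors are known for mean-field models [BEGK, BBI, KL], and on a fixed graph as $\beta\to\infty$ [BH, DHJN]. For dense random couplings, Bovier, den Hollander, Marello, Pulvirenti and Slowik [BHMPS] determine the crossover time up to a random factor of order one. I know of no earlier sharp prefactor on a bounded-degree random graph at fixed temperature.

### 1.3 New results

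Sample a configuration from $\nu_*$ and set its root spin once to $+$ and once to $-$. Run the monotonically coupled Glauber dynamics on $\mathbb T$ from these two configurations. Let $D(t)$ be the expected number of disagreements at time $t$, and put
$$\kappa=\lim_{t\to\infty}t^{-1}\log D(t).$$
Let $\mathsf C_1=\mathsf C_2=0$, and let $\mathsf C_j$, $j\ge3$, be independent Poisson variables with means $b^j/2j$. These are the limiting cycle counts of $G$. For $0<t<b^{-1/2}$ put
$$W(t)=\prod_{j\ge1}(1+t^j)^{\mathsf C_j}e^{-(bt)^j/2j}.$$
Fix $m_1\in(m_*,m_+)$. Let $\tau$ be the hitting time of $\{m>m_1\}$ from the all-minus state. Let $T_n=E\tau$ be its mean given $G$.

**Theorem 1.** *Let $1/b<\theta<1/\sqrt b$ and $0\le B<B_c$. Then $\kappa$ exists and lies in $(0,\infty)$, and*
$$e^{-n\Delta}\,T_n\ \Longrightarrow\ \frac{2\pi}{\kappa}\sqrt{\frac{b\theta_*-1}{1-b\theta_-}}\;\frac{W(\theta_-)}{W(\theta_*)} .$$
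*Moreover, the following limits hold in probability over $G$.*

1. *$P(\tau>sT_n)\to e^{-s}$ for every $s>0$.*
2. *$t_{\rm rel}/T_n\to1$ if $B>0$, and $t_{\rm rel}/T_n\to1/2$ if $B=0$.*
3. *$\max_{\sigma,\sigma'}\|P_{st_{\rm rel}}(\sigma,\cdot)-P_{st_{\rm rel}}(\sigma',\cdot)\|_{\rm TV}\to e^{-s}$ for every $s>0$, so $t_{\rm mix}\asymp t_{\rm rel}$. If $B>0$, then $t_{\rm mix}(\varepsilon)/t_{\rm rel}\to\log(1/\varepsilon)$.*

**Theorem 2.** *Let $B=0$ and $b\theta>1$. If $b\theta^2\le1$, then $n^{-1}\log t_{\rm mix}\to\Delta$ in probability. If $b\theta^2>1$, there is $c>0$ such that, with high probability,*
$$\sum_{|m(\sigma)|\le2/n}w(\sigma)\le e^{n(\phi(0)-c)}\qquad\text{and}\qquad t_{\rm mix}\ge e^{n(\Delta+c)} .$$

The first inequality proves the conjecture of [GPY]. We do not determine the exponent when $b\theta^2>1$.

### 1.4 Method

As in [BHMPS], the crossover time is a ratio of two *unnormalized* quantities: the weight of a well, and $Z$ times a capacity. Each is compared with an annealed quantity, and bounded differences control the local statistics.

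In [BHMPS], the Hamiltonian is uniformly within $O(\sqrt n)$ of its mean. At bounded degree the discrepancy has order $n$. We show that, near the saddle, configurations with non-annealed local statistics have negligible total weight. Integration by parts turns this law of large numbers into a Gaussian limit with one unstable direction (Section 5). Monotonicity and expansion then connect that direction to the wells (Section 6). No mixing estimate at fixed magnetization is needed.

**Notation.** Put $\Gamma(f,g)=\frac12\sum_vc_v\nabla_vf\nabla_vg$, so that $\mu(fLg)=-\mu\Gamma(f,g)$. The rates $c_v$ are bounded below, and one flip changes $w$ by a bounded factor. We use $L,\Gamma,P_t$ on $\mathbb T$ as well.

The *empirical measure* $\pi_\sigma$ is the law of the pullback of $\sigma$ under a uniformly random covering map $\mathbb T\to G$. It is automorphism invariant. Neighbourhoods of measures refer to the weak topology. The hypotheses of Theorem 1 are in force until the proof of Theorem 2.

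## 2. Annealed estimates

In this section $\mathbb E$ refers to the configuration model. That model is simple with probability bounded below, and conditioning on simplicity gives $G$.

Give the vertices types with frequencies $p$, and let $\psi>0$ be a symmetric kernel on types. Let $\mathcal F(p)$ be the maximum of $H(q)+q(\log\psi)$ over couplings $q$ of $p$ with itself. By Lagrange multipliers the maximizer is $q(s,t)=\psi(s,t)f(s)f(t)$. Hence $\mathcal F(p)=-2p(\log f)$, and the derivative of $\mathcal F$ in a direction $\dot p$ is $-2\dot p(\log f)$.

List the half-edges in random order and pair consecutive ones. This gives
$$\mathbb E\prod_{\rm edges}\psi=e^{dn(\mathcal F(p)/2-H(p))}\,\frac{\Pi_q}{\Pi_{p\otimes p}},\tag{2}$$
where $\Pi_q$ is the probability that $dn/2$ independent $q$-pairs contain each type $s$ exactly $dnp(s)$ times.

The ratio in (2) is at most polynomial in $n$. By the local central limit theorem it is asymptotic to $\prod_\lambda(1+\lambda)^{-1/2}$, locally uniformly in $p>0$. Here $\lambda$ runs over the nontrivial eigenvalues of the Markov kernel $q(s,t)/p(s)$.

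Take $\psi(s,t)=e^{\beta st}$, and let $\mathsf Z(m)=\sum_{m(\sigma)=m}w(\sigma)$. Then $\mathbb E\mathsf Z(m)\le n^Ce^{n\phi(m)}$ for all attainable $m$. Locally uniformly in $m=\mathsf m(y)\in(-1,1)$,
$$\mathbb E\mathsf Z(m)\sim\sqrt{\frac2{\pi n(1-m^2)(1+\ell'(y))}}\;e^{n\phi(m)}.\tag{3}$$

The *planted law* is the law of the graph reweighted by $\prod\psi$, for fixed $\sigma$. Under it, the edge types are independent $q$-pairs conditioned on the event defining $\Pi_q$. The half-edges of each type are assigned to the slots of that type by independent uniform bijections.

**Lemma 3** (valid for every $\beta$). *For each $y$ and each neighbourhood $\mathcal U$ of $\nu_y$, there are $\epsilon,c>0$ such that, for large $n$ and $|m-\mathsf m(y)|\le\epsilon$,*
$$\mathbb E\sum_{m(\sigma)=m}w(\sigma)1\{\pi_\sigma\notin\mathcal U\}\le e^{-cn}\,\mathbb E\mathsf Z(m).$$

*Proof.* It suffices to control $\pi_\sigma(\varphi)$ under the planted law for one local function $\varphi$. The conditioning event has polynomial probability. So, by Hoeffding's inequality, the edge-type frequencies are within $\eta$ of $q$ except with exponentially small probability.

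Given such a list of edge types, exposing a ball edge by edge shows that $\pi_\sigma(\varphi)$ has mean $\nu_y(\varphi)+O(\eta+\epsilon)+o(1)$. A transposition in either bijection changes $\pi_\sigma(\varphi)$ by $O(1/n)$. The bounded differences inequality for random permutations finishes the proof. ∎

The next lemma uses small subgraph conditioning, as [PrS] does at the critical temperature.

**Lemma 4.** *If $m_n\to\mathsf m(y)$, then $\mathsf Z(m_n)/\mathbb E\mathsf Z(m_n)$ is bounded in $L^2$. It converges in law to $W(\ell'(y))>0$, jointly with the cycle counts. Here $\mathsf C_1,\mathsf C_2$ are also Poisson with means $b^j/2j$.*

*Proof.* Put $\vartheta=\ell'(y)$. By Janson's theorem [J, Theorem 1], it suffices to check two conditions:

- Under the planted law, the cycle counts converge to independent Poisson variables with means $(1+\vartheta^j)b^j/2j$.
- $\mathbb E\mathsf Z^2/(\mathbb E\mathsf Z)^2\to\exp\sum_j\vartheta^{2j}b^j/2j=(1-b\vartheta^2)^{-1/2}$.

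Under the planted law, a fixed number of disjoint pairs of half-edges, with types $(s_i,t_i)$, are all matched with probability asymptotic to $\prod_i q(s_i,t_i)/(dn\,p(s_i)p(t_i))$. So the mean number of $j$-cycles tends to $\frac{b^j}{2j}\operatorname{tr}(q/p)^j=\frac{b^j}{2j}(1+\vartheta^j)$. Joint factorial moments factorize in the limit, since overlapping cycles contribute $O(1/n)$. This proves the first condition.

For the second, apply (2) with kernel $\psi\otimes\psi$ and frequencies $p_z(s,t)=p(s)p(t)+zst/4$. Write $H(z)=H(p_z)$. The exponent of the $z$-term of $\mathbb E\mathsf Z^2$ is, up to a constant,
$$\Phi(z)=\tfrac d2\mathcal F(p_z)-bH(z).$$
For a positive function $f$ on $\{\pm1\}^2$, call $\frac14\sum st\log f(s,t)$ its coupling. Let $J$ be the coupling of the multiplier $f$, and $\tilde J$ that of $(\psi\otimes\psi)f$. Since $p_z=f\cdot(\psi\otimes\psi)f$,
$$H'=-(J+\tilde J),\qquad\Phi'=-(J-b\tilde J).$$

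Applying $\psi$ to the first variable of $e^{y_1s+y_2t+Jst}$ replaces $J$ by $\frac12(\ell(y_1+J)-\ell(y_1-J))$. Doing this in both variables gives $\tilde J=\eta J$ with $0\le\eta\le\theta^2$. Moreover $\eta\to\vartheta^2$ as $z\to0$ and $n\to\infty$. Thus
$$\Phi'=\frac{1-b\eta}{1+\eta}\,H'.$$
Since $b\theta^2<1$, this gives $\Phi(z)-\Phi(0)\le-cz^2$ on the whole range of $z$.

Laplace's method, relative to the hypergeometric law of $z$, contributes
$$\sqrt{H''(0)/\Phi''(0)}\to\sqrt{(1+\vartheta^2)/(1-b\vartheta^2)}.$$
The limiting eigenvalues at $z=0$ are $\vartheta,\vartheta,\vartheta^2$, so the prefactors in (2) contribute $(1+\vartheta^2)^{-1/2}$. The product is as required. ∎

Let $a=\phi''(m_*)$, $\Omega_+=\{m>m_*\}$ and $\Omega_-=\Omega\setminus\Omega_+$. Let $m_{*,n}$ be an attainable magnetization nearest to $m_*$. Define
$$Z_\pm=w(\Omega_\pm),\qquad \mu_\pm=\mu(\cdot\mid\Omega_\pm),\qquad Z_*=\sqrt{\frac{\pi n}{2a}}\,\mathsf Z(m_{*,n}),$$
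$$Q_n=w/Z_*,\qquad x=\sqrt{an}\,(m-m_*).$$

The limit in Lemma 4 is a function of the cycle counts. So the convergence is joint for finitely many sequences $m_n$. In particular, the $L^1$ distance between two normalized slices tends to $0$, uniformly over slices within $n^{-1/3}$ of a fixed point. Summing (3), using (1) and conditioning on simplicity, we get
$$\Big(e^{-n\phi(m_i)}\sqrt{|1-b\theta_i|}\;Z_i\Big)_{i\in\{-,*,+\}}\Longrightarrow\big(W(\theta_i)\big)_i .\tag{4}$$

Let $\mathsf N$ be the non-backtracking operator on directed edges, $(\mathsf Nf)_{u\to v}=\sum_{t\sim u,\,t\ne v}f_{t\to u}$. Call a deterministic sequence of $d$-regular graphs *good* if it has the following properties.

- **(G1)** It converges locally to $\mathbb T$. For each $j\ge1$, $\limsup_n\|\mathsf N^j|_{\mathbf 1^\perp}\|\le C_d\,j\,b^{j/2}$.
- **(G2)** $\mathsf Z(m)\le e^{n\phi(m)+o(n)}$ uniformly in $m$, and $Z_i=e^{n\phi(m_i)+o(n)}$ for $i\in\{-,*,+\}$.
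- **(G3)** The image of $Q_n$ under $x$ converges vaguely to $(2\pi)^{-1/2}e^{x^2/2}dx$.
- **(G4)** For each neighbourhood $\mathcal U$ of $\nu_*$ there is $\epsilon>0$ with $Q_n(|m-m_*|\le\epsilon,\ \pi_\sigma\notin\mathcal U)\to0$.

All four hold in probability. Properties (G2)–(G4) follow from Lemmas 3 and 4, (3), (4) and Markov's inequality.

For (G1), Friedman's theorem [F] bounds the nontrivial adjacency eigenvalues $\lambda$ by $2\sqrt b+o(1)$ in modulus. By [LP, Proposition 3.1], $\mathsf N|_{\mathbf 1^\perp}$ is unitarily equivalent to a direct sum of entries $\pm1$ and triangular $2\times2$ blocks. The diagonal entries of a block solve $z^2-\lambda z+b=0$, and its off-diagonal entry has modulus at most $2b$. This gives the norm bound.

Properties (G1)–(G4) amount to countably many limits. So every subsequence has a further subsequence along which $G$ is almost surely good. **From now on we fix a good sequence.**

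## 3. Two facts on the tree

The first fact is a form of the spectral gap on trees [BKMP].

**Lemma 5.** *For each $y$ and all local $f$, $\operatorname{Var}_{\nu_y}f\le C_y\sum_v\nu_y[(\nabla_vf)^2]$.*

*Proof.* We use [CLV, Theorem 1.12]. For a spin system of bounded degree, it gives a modified log-Sobolev inequality, and hence this Poincaré inequality, with a volume-independent constant. Its hypotheses are that, under every pinning, the marginals are bounded below and the influence matrix has bounded largest eigenvalue.

The restriction of $\nu_y$ to a ball is a spin system with vertex weight $p$ and edge weight $q/(p\otimes p)$. Its conditional marginals are bounded below. Since $\ell'\le\theta$, the influence of $u$ on $v$ is at most $\theta^{\operatorname{dist}(u,v)}$ under any pinning.

The distance-$j$ matrix of $\mathbb T$ has norm at most $2(j+1)b^{j/2}$, by Schur's test with weights $b^{-|v|/2}$. Since $\theta\sqrt b<1$, the influence matrices have bounded norm. ∎

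**Lemma 6.** *If $y_*<y<y_+$, then $\liminf_{t\to\infty}\nu_y(P_t\sigma_o)\ge m_+$.*

*Proof.* Put $B'=y-b\ell(y)$, which is less than $B$. The dynamics dominates the one with field $B$ on $\{|v|\le R\}$ and field $B'$ elsewhere. The latter is reversible for
$$\nu^R\propto\exp\Big((B-B')\sum_{|v|\le R}\sigma_v\Big)\nu_y .$$
This density is bounded above and below, so $\nu^R$ also satisfies a Poincaré inequality. Hence the modified dynamics started from $\nu_y$ converges to $\nu^R$.

Finally $\nu^R(\sigma_o)=\tanh(B+d\,\ell(y_R))$, where $y_0=y$ and $y_{j+1}=B+b\ell(y_j)$. As $R\to\infty$ we have $y_R\to y_+$, so $\nu^R(\sigma_o)\to m_+$. ∎

## 4. The wells

Couple all initial states monotonically, using the same clocks and uniform marks. Let $X^\pm$ start from all-plus and all-minus.

Call a sequence $h=h_n:\Omega\to[0,1]$ *admissible* if each $h_n$ is increasing and $\|Lh_n\|_\infty\le e^{-cn}$ for some fixed $c>0$. Write $h_\pm$ for its values at all-plus and all-minus. The use of almost harmonic functions is in the spirit of [LMS].

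We give the arguments for the plus side. Those for the minus side are symmetric.

**Lemma 7.** *For coupled chains $X\le X'$ and $\eta>0$,*
$$\sum_{j\in\mathbb N}P\big(X_j\ne X'_j,\ m(X'_j)-m(X_j)\le\eta\big)\le e^{C_0\eta n}.$$

*Proof.* On the $j$th event the chains disagree at no more than $\eta n$ sites. With conditional probability at least $e^{-C_0\eta n}$, the following happens during $(j,j+1]$: each of these sites rings once, with a mark that forces $+$, and none of their other neighbours rings. The chains then coalesce in this interval. They can coalesce in only one interval. ∎

Put $t_0=e^{n\Delta/2}$. For each $\eta>0$ there is $c(\eta)>0$ such that, for large $n$,
$$P_{\mu_\pm}\big(|m(X_t)-m_\pm|>\eta\big)\le e^{-c(\eta)n}\qquad(t\le t_0).\tag{5}$$
Indeed, the law of $X_t$ is at most $w/Z_\pm$. By (G2), this bounds the part of the event inside $\Omega_\pm$. It also bounds the expected number of exits from $\Omega_\pm$ before $t_0$ by $t_0e^{-n\Delta+o(n)}$.

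For fixed $t$, the spin $X_t(v)$ is determined by the data within distance $R$ of $v$, with probability tending to $1$ as $R\to\infty$. So $\pi_{\sigma_n}\to\pi$ implies $m(X_t^{\sigma_n})\to\pi(P_t\sigma_o)$ in probability.

On $\mathbb T$, the dynamics from all-plus decreases to the maximal Gibbs measure $\nu_{y_+}$. On $G$, the law of $X_t^+$ decreases in $t$. Hence for each $\eta>0$ there is $T$ with
$$\sup_{t\ge T}P\big(m(X_t^+)>m_++\eta\big)\to0,\qquad\sup_{t\ge T}P\big(m(X_t^-)<m_--\eta\big)\to0.\tag{6}$$

**Lemma 8.** *Let $h$ be admissible. Then $\mu_\pm(h)=h_\pm+o(1)$. If $\pi_{\sigma_n}\to\nu_y$ with $y_*<y<y_+$, then $h(\sigma_n)=h_++o(1)$.*

*Proof.* Start $X$ from $\mu_+$ or from $\sigma_n$. We claim that for each $\eta>0$ there is $T$ with
$$\sup_{T\le t\le t_0}P\big(m(X_t)<m_+-\eta\big)\to0.\tag{7}$$
For $\mu_+$ this is (5).

For $\sigma_n$, fix a small $\eta'>0$ and let $X'$ start from $\mu_+$. By Lemma 6, (5) and (6), there is $T$ such that, with high probability, $X_T$ and $X'_T$ both lie in $\Omega_+$ and within Hamming distance $\eta'n$ of $X_T^+$.

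The law of $X_T'$ is at most $w/Z_+$. Summing over Hamming balls of radius $2\eta'n$ shows that the law of $X_T$, restricted to this event, is at most $e^{\delta(\eta')n}\mu_+$. Here $\delta(\eta')\to0$ as $\eta'\to0$. Choose $\eta'$ with $\delta(\eta')<c(\eta)$. Then (5) gives (7).

Take $N=\lceil e^{3C_0\eta n}\rceil$, with $\eta$ so small that $N\le t_0$ and $N\|Lh\|_\infty\to0$. By (6), (7) and Lemma 7,
$$\sum_{j\le N}P(X_j\ne X_j^+)\le e^{2C_0\eta n}+o(N).$$
The terms are non-increasing, so $P(X_N\ne X_N^+)\to0$. Therefore
$$0\le h_+-Eh(X_0)\le P(X_N\ne X_N^+)+2N\|Lh\|_\infty\to0.\qquad∎$$

## 5. The Gaussian limit at the saddle

On $\mathbb T$, put $\partial_vf=-\sigma_v\nabla_vf$ and $|||f|||=\sum_v\|\nabla_vf\|_\infty$. Define
$$\Lambda(f)=\sum_v\nu_*\Gamma(\sigma_v,f)=\sum_v\nu_*(c_v\partial_vf),$$
so that $|\Lambda(f)|\le|||f|||$.

By local convergence, $\Gamma(L^ix,L^jx)(\sigma)=\pi_\sigma(g_{ij})+o(1)$ uniformly in $\sigma$. Here $g_{ij}$ is the local function
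$$g_{ij}=\frac a2\,c_o\sum_{u,v}(\nabla_oL^i\sigma_u)(\nabla_oL^j\sigma_v).$$
Exchange $o$ and $v$ by an automorphism, and then use reversibility. This gives
$$\nu_*(g_{ij})=a\sum_u\nu_*\Gamma(L^i\sigma_u,L^j\sigma_o)=a\Lambda(L^{i+j}\sigma_o).$$
The matrix $(g_{ij})$ is positive semidefinite. By Hamburger's theorem there is a finite positive measure $\rho$ on $\mathbb R$ with
$$\int s^j\,d\rho=a\Lambda(L^j\sigma_o)\qquad(j\ge0).$$

The function $L^j\sigma_o$ is a sum of at most $\prod_{i<j}(1+di)$ terms. Each is bounded by $2^j$ and depends on at most $1+dj$ spins. Hence
$$\|L^j\sigma_o\|_\infty+|||L^j\sigma_o|||\le C^{j+1}j!.\tag{8}$$
So $\rho$ has an exponential moment, and polynomials are dense in $\mathcal H=L^2((1+s^4)\rho)$.

From now on $p,q$ denote real polynomials. Put
$$U_p=p(L)x,\qquad Y_p=LU_p,\qquad\alpha_p=\int p\,d\rho,\qquad\gamma_{pq}=\int s\,pq\,d\rho .$$
By locality, $|\nabla_vU_p|\le C/\sqrt n$ and $|Y_p|\le C\sqrt n$. By (G4), for each $\eta>0$ there is $\epsilon>0$ with
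$$Q_n\Big(|m-m_*|\le\epsilon,\ \Big|\Gamma(U_p,U_q)-\int pq\,d\rho\Big|>\eta\Big)\to0.\tag{9}$$

**Lemma 9.** *Under $Q_n$, the variable $x$ and any finitely many $Y_p$ converge jointly to a measure $Q$. Under $Q$, the variable $x$ has density $(2\pi)^{-1/2}e^{x^2/2}$. Given $x$, the $Y_p$ are Gaussian with means $\alpha_px$ and covariances $\alpha_p\alpha_q-\gamma_{pq}$.*

*The convergence holds for continuous test functions that vanish for large $|x|$ and grow at most linearly.*

*Proof.* Drop the index $p$, and let $\chi\in C_c^\infty(\mathbb R)$. Then
$$I:=\int\chi(x)^2Y^2dQ_n=-\int\Gamma(U,\chi^2Y)\,dQ_n .$$
The last integrand vanishes for large $|x|$. Its modulus is at most $C(1+|\chi Y|+|Y|/\sqrt n)$. Thus $I\le C+C\sqrt I$, and $I$ is bounded. This gives tightness and uniform integrability.

Let $Q$ be a subsequential limit. Its $x$-marginal is given by (G3). Integration by parts, Taylor's formula and (9) yield
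$$\int Y\chi(x)e^{itY}dQ=-\int\big(\alpha\chi'(x)+i\gamma t\chi(x)\big)e^{itY}dQ .$$
So the locally bounded function
$$g(x,t)=e^{(x^2-\gamma t^2)/2}\,Q(e^{itY}\mid x)$$
solves $\partial_tg=i\alpha\,\partial_xg$ in the sense of distributions. It is continuous in $t$, and $g(x,0)=e^{x^2/2}$.

If $\alpha\ne0$, this is the Cauchy–Riemann equation in $x+i\alpha t$. Weyl's lemma and the identity theorem give $g=e^{(x+i\alpha t)^2/2}$. If $\alpha=0$, the same formula is immediate. Hence
$$Q(e^{itY}\mid x)=e^{i\alpha tx-(\alpha^2-\gamma)t^2/2}.$$
Since $p\mapsto Y_p$ is linear, this identifies the joint law. ∎

**Lemma 10.** *The limit $\kappa$ exists and is positive and finite. The restriction of $\rho$ to $(0,\infty)$ is a single atom, located at $\kappa$.*

*Proof.* Variances are nonnegative, so Lemma 9 gives $\int sp^2d\rho\le(\int p\,d\rho)^2$. By density this holds for all $p\in\mathcal H$. If two disjoint subsets of $(0,\infty)$ had positive mass, a mean-zero combination of their indicators would violate it. So the support of $\rho$ contains at most one positive point.

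Let $R(t)=\Lambda(P_t\sigma_o)$. We have $|||P_tf|||\le e^{Ct}|||f|||$ by [L, Theorem I.3.9]. Together with (8), this gives
$$R(t+u)=\sum_j\frac{u^j}{j!}\Lambda(P_tL^j\sigma_o)\qquad(0\le u<u_0),$$
with $u_0>0$ independent of $t\ge0$. Thus $R$ is analytic on $(0,\infty)$, and $aR(t)=\int e^{ts}d\rho$ for small $t$. The support of $\rho$ is bounded above, so this identity extends to all $t>0$.

By monotonicity, every term in the sum defining $R(t)$ is nonnegative. Keep only the terms with $|v|=j$ and integrate in time. By Lemma 5,
$$\int_0^tR\ \ge\sum_{|v|=j}\operatorname{Cov}_{\nu_*}(\sigma_v,\sigma_o-P_t\sigma_o)\ \ge\ d\,b^{j-1}(1-m_*^2)\big(\theta_*^j-e^{-ct}\big).$$
Take $j=\lfloor c't\rfloor$ with $c'$ small. Since $b\theta_*>1$, the right side grows exponentially. So $\rho$ has a positive atom, and its location is $\lim t^{-1}\log R(t)$.

Finally, by invariance, $D(t)=\frac12\sum_v\nu_*(\partial_vP_t\sigma_o)\asymp R(t)$. ∎

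## 6. There are no traps next to the saddle

We first classify the Gibbs measures near $\nu_*$ that can occur on our graphs.

**Lemma 11.** *There is a closed neighbourhood $\mathcal U$ of $\nu_*$ with the following property. Suppose $\pi_{\sigma_n}\to\pi\in\mathcal U$, and $\pi$ is Gibbs for a field $B'$ with $|B'-B|\le1$. Then $\pi=\nu_y$ for some $y$.*

*Proof.* On functions of directed edges, define $F\mathbf y=B'+\mathsf N\ell(\mathbf y)$. Norms and the standard deviation $\operatorname{sd}$ refer to a uniform directed edge. By (G1) and $\theta\sqrt b<1$, we can fix $k$ with $\theta^k\|\mathsf N^k|_{\mathbf 1^\perp}\|\le1/10$ for large $n$.

Write $\mathbf y=\bar y+f$, with $\bar y$ constant and $f$ of mean zero. Linearizing at $\bar y$ gives
$$F^k\mathbf y=F^k\bar y+\lambda\mathsf N^kf+e,$$
where $F^k\bar y$ is constant and $0<\lambda\le\theta^k$. The remainder satisfies $|e|\le2\theta^k\mathsf N^k|f|$ and $\|e\|_1\le C_k\|f\|_2^2$.

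Split $|f|$ into its mean and its mean-zero part. Then
$$\|e\|_2^2\le2\langle|e|,\theta^k\mathsf N^k|f|\rangle\le C_k'\|f\|_2^3+\tfrac15\|f\|_2\|e\|_2 .$$
So $\|e\|_2\le\frac25\|f\|_2$ when $\|f\|_2$ is small. Hence there is $\eta_0>0$, independent of $B'$ and $n$, such that
$$\operatorname{sd}(\mathbf y)\le\eta_0\quad\Longrightarrow\quad\operatorname{sd}(F^k\mathbf y)\le\tfrac12\operatorname{sd}(\mathbf y).\tag{10}$$

On both $G$ and $\mathbb T$, define
$$\mathbf y^1_{u\to v}=B'+\beta\sum_{t\sim u,\,t\ne v}\sigma_t,\qquad \mathbf y^{R+1}=F\mathbf y^R .$$
This recursion commutes with covering maps. So $\operatorname{sd}(\mathbf y^R(\sigma))^2=\operatorname{Var}_{\pi_\sigma}(\mathbf y^R_{\vec e})$ for any directed edge $\vec e$ of $\mathbb T$.

On $\mathbb T$, the message $\mathbf y^R_{\vec e}$ depends on $b^R$ spins, and flipping one changes it by at most $2\beta\theta^{R-1}$. Lemma 5 gives $\operatorname{Var}_{\nu_*}(\mathbf y^R_{\vec e})\le C(b\theta^2)^R$. Fix $R$ making this less than $\eta_0^2/4$, and set
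$$\mathcal U=\Big\{\pi:\sup_{|B'-B|\le1}\operatorname{Var}_\pi(\mathbf y^R_{\vec e})\le\eta_0^2/2\Big\}.$$

For $\pi$ as in the statement, (10) gives $\operatorname{Var}_\pi(\mathbf y_{\vec e}^{R+jk})\le4^{-j}\eta_0^2$. The messages are bounded. So along a subsequence of depths they converge in $L^2(\pi)$ to a constant $y$, the same for every edge.

The $\mathbf y^R$ are the cavity fields induced by the spins at depth $R$. By the Gibbs property, the marginal of $\pi$ on every ball is therefore the Ising measure with field $B'$ in the interior and $y$ on the leaves. Consistency of these marginals gives $y=B'+b\ell(y)$, and so $\pi=\nu_y$. ∎

**Proposition 12.** *Let $h$ be admissible and $\delta>0$. There is $C_\delta<\infty$ such that, for every $K$,*
$$\limsup_nQ_n\big(0<\pm x\le K,\ |h-h_\pm|>2\delta\big)\le C_\delta .$$

*Proof.* By Lemma 10 and density, we can fix a polynomial $p$ with $\gamma_{pp}=1$. Put $U=U_p$ and $Y=Y_p$. Choose $\epsilon>0$ so small that the following hold on the slab $|m-m_*|\le5\epsilon$:

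- $m<m_+$ and $\phi(m)-\phi(m_*)\le25a\epsilon^2$;
- outside a set of $Q_n$-mass $o(1)$, we have $\pi_\sigma\in\mathcal U$ and $\Gamma(U,Y)\ge1/2$.

The second condition is available by (G4) and (9). Also require $5000a\epsilon\le1$ and $25a\epsilon^2<c$, where $c$ is the admissibility constant.

*Step 1: an energy bound.* Let $f=\max(h_+-\delta-h,0)$. This function is decreasing, and $Lf\ge-e^{-cn}$ by convexity.

Let $S=\{m\le m_*+5\epsilon\}$, and let $L_S$ be the generator with jumps out of $S$ suppressed. Let $\mathcal D_S$ be its Dirichlet form with respect to $Q_n$. The suppressed jumps are upward flips, so $L_Sf\ge Lf$ on $S$.

Put $\chi=\min(\max(x,0),1)$ and $g=\chi f$. We use the identity
$$(\nabla_v(\chi f))^2=\nabla_v(\chi^2f)\nabla_vf+f(\sigma)f(\sigma^v)(\nabla_v\chi)^2 .$$
Together with (G2) and (G3), it gives
$$\mathcal D_S(g)\le e^{-cn}Q_n(|m-m_*|\le5\epsilon)+CQ_n(|x|\le2)\le C.\tag{11}$$

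*Step 2: for large $n$, every slice with $m-m_*\in[\epsilon/2,3\epsilon]$ has $\int_{\rm slice}g^2dQ_n\le1$.* We use the principle that small dissipation forces the Gibbs property, which goes back to Holley; see also [S].

Suppose the claim fails along a subsequence, at magnetizations $\hat m_n$. Put
$$V(m)=500a(m-\hat m_n)^2,\qquad\tilde Q=e^{-nV}Q_n,\qquad A=\int_Sg^2d\tilde Q\ge1,\qquad\hat Q=A^{-1}g^21_S\tilde Q .$$
Then $\hat Q$ is a probability measure supported in the slab, and $\hat Q\le\tilde Q\le Q_n$. Since $500/16>25$, we have $\hat Q(|m-\hat m_n|\ge\epsilon/4)\to0$. So, with $\hat Q$-probability tending to $1$,
$$g>0,\qquad\pi_\sigma\in\mathcal U,\qquad m-m_*\in[\epsilon/4,4\epsilon].\tag{12}$$

Let $\varphi$ be a local function on $\mathbb T$ that does not depend on $\sigma_o$. Let $\varphi_v(\sigma)$ be its average over covering maps sending $o$ to $v$. Set $\varphi_v=0$ if the relevant ball around $v$ is not a tree. Put
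$$t_v=\sigma_v-\tanh\Big(B-V'(m)+\beta\sum_{u\sim v}\sigma_u\Big),\qquad\Sigma=\frac1n\sum_v\varphi_vt_v .$$
These satisfy
$$\tilde Q(\sigma)t_v(\sigma)+\tilde Q(\sigma^v)t_v(\sigma^v)=O(1/n)\,\tilde Q(\sigma),\qquad\nabla_v\varphi_v=0,\qquad\nabla_v\Sigma=O(1/n).$$

In $\hat Q(\Sigma^2)=n^{-1}\sum_v\hat Q(\Sigma\varphi_vt_v)$, pair $\sigma$ with $\sigma^v$. Unpaired terms lie on the top slice of $S$, which has $\hat Q$-mass $o(1)$. By Cauchy–Schwarz and (11),
$$\hat Q(\Sigma^2)\le o(1)+\frac C{nA}\sum_v\int_{\sigma,\sigma^v\in S}|\nabla_v(g^2)|\,d\tilde Q\le o(1)+C\sqrt{\frac{\mathcal D_S(g)}{nA}}\to0 .$$

By a diagonal argument and compactness, we can choose $\sigma_n$ satisfying (12) such that $\pi_{\sigma_n}\to\pi$, $B-V'(m(\sigma_n))\to B'$, and $\Sigma(\sigma_n)\to0$ for every $\varphi$. Then $|B'-B|\le1$. The measure $\pi$ satisfies the single-site DLR equations for the field $B'$, so it is Gibbs.

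Lemma 11 gives $\pi=\nu_y$, and (12) gives $y_*<y<y_+$. By Lemma 8, $h(\sigma_n)=h_++o(1)$. This contradicts $g(\sigma_n)>0$.

*Step 3: a Poincaré inequality on the slab.* Let $F$ be $g$ multiplied by a cutoff that is $1$ for $m\le m_*+\epsilon$, is $0$ for $m\ge m_*+2\epsilon$, and is linear in between. There are at most $n+1$ slices, so Steps 1 and 2 give
$$\mathcal D(F):=\int\Gamma(F,F)\,dQ_n\le2\mathcal D_S(g)+\frac Cn\int_{\epsilon/2\le m-m_*\le3\epsilon}g^2dQ_n\le C .$$

Integrate $F^2\tanh Y$ against $LU=Y$ by parts. The product rule and Cauchy–Schwarz give
$$\int F^2\Big(Y\tanh Y+\frac{\Gamma(U,Y)}{\cosh^2Y}+O(n^{-1/2})\Big)dQ_n\le\frac C{\sqrt n}\sum_v\int|\nabla_v(F^2)|\,dQ_n\le C\|F\|\sqrt{\mathcal D(F)},$$
where the norm is that of $L^2(Q_n)$.

The bracket is bounded below everywhere. Since $Y\tanh Y\ge\tanh^2Y$, it is at least $1/3$ on the slab, outside a set of mass $o(1)$. Hence $\|F\|^2\le C\|F\|+o(1)$, and $\|F\|$ is bounded.

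For large $n$, we have $F>\delta$ on $\{1\le x\le K,\ h<h_+-2\delta\}$. So this set has mass at most $C/\delta^2$. The set $\{0<x<1\}$ has bounded mass by (G3). ∎

## 7. The flux through the saddle

Define
$$r_\pm=\frac\kappa{2\pi}\frac{Z_*}{Z_\pm},\qquad r=r_-+r_+ .$$
Fix $m_2\in(m_-,m_*)$. Let $\operatorname{cap}$ be the minimum of $\mu\Gamma(u,u)$ over functions $u$ equal to $0$ on $\{m\le m_2\}$ and to $1$ on $\{m>m_1\}$.

**Proposition 13.** *We have $Z\operatorname{cap}\le(\frac\kappa{2\pi}+o(1))Z_*$. For admissible $h$,*
$$\mu_-(Lh)=r_-\big(h_+-h_-+o(1)\big),\qquad\mu_+(Lh)=-r_+\big(h_+-h_-+o(1)\big).$$

The sequence $h$ is arbitrary. So the errors here, and in the first statement of Lemma 8, are uniform over $h$ with a given admissibility constant.

*Proof.* *The unstable coordinate.* Let $p_*=1_{\{\kappa\}}/\sqrt{\kappa\rho(\{\kappa\})}$. Choose a polynomial $p$ close to $p_*$ in $\mathcal H$, with $\gamma_{pp}=1$. Put
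$$\xi=Y_p,\qquad\kappa_p=\int s^2p^2d\rho,\qquad q=(s-\kappa_p)p,\qquad\zeta=Y_q .$$
Then $L\xi=\kappa_p\xi+\zeta$ and $\gamma_{pq}=0$. By (9), $\Gamma(\xi,\xi)\to\kappa_p$ in $Q_n$-measure on bounded ranges of $x$. As $p\to p_*$, we have $\kappa_p\to\kappa$ and $e_p^2:=\alpha_q^2-\gamma_{qq}\to0$, while $\alpha:=\alpha_p\ge1$ stays bounded.

Put $\bar\alpha=\sqrt{\alpha^2-1}$. By Lemma 9, under $Q$ we can write
$$\xi=\alpha x+\bar\alpha z,\qquad\zeta=\alpha_qx+\lambda z+z'',\qquad\bar\alpha\lambda=\alpha\alpha_q .$$
Here, given $x$, the variables $z,z''$ are independent centred Gaussians, $z$ is standard, and $\lambda^2+\operatorname{Var}z''=e_p^2$.

Put $z'=\bar\alpha x+\alpha z$. The hyperbolic rotation $(x,z)\mapsto(\xi,z')$ preserves $e^{(x^2-z^2)/2}dx\,dz$. In the new coordinates,
$$x=\alpha\xi-\bar\alpha z',\qquad\zeta=(\lambda/\alpha)z'+z''.$$
It follows that
$$Q(\xi\in ds)=\frac{e^{s^2/2}}{\sqrt{2\pi}}ds,\qquad Q(|\zeta|\mid\xi)\le e_p,\qquad Q(x\xi\le0)\le\bar\alpha .\tag{13}$$
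The last bound uses $P(z'\ge t)\le e^{-t^2/2}$ and $\alpha^2-\bar\alpha^2=1$.

*The test function.* We use the usual error-function profile [BEGK] in the coordinate $\xi$. Let $\omega_K$ be an even smooth function that equals $1$ on $[-K,K]$ and decreases to $0$ on $[K,K+1]$, with derivatives bounded uniformly in $K$. Put
$$z_K=\int\omega_K(t)e^{-t^2/2}dt,\qquad\Psi(s)=\frac1{z_K}\int_{-\infty}^s\omega_K(t)e^{-t^2/2}dt,$$
$$u=1_{x>0}+\omega_{K'}(x)\big(\Psi(\xi)-1_{x>0}\big).$$
This is a smooth function of $(x,\xi)$, and it equals $1_{x>0}$ for $|x|\ge K'+1$.

Taylor's formula and (9) give
$$Lu=\omega_{K'}(x)\Big[\frac{\kappa_p}{z_K}\omega_K'(\xi)e^{-\xi^2/2}+\Psi'(\xi)\zeta\Big]+\mathrm{Err},$$
$$\Gamma(u,u)=\kappa_p\,\omega_{K'}(x)^2\Psi'(\xi)^2+\mathrm{Err}.$$
Each error is the sum of a term tending to $0$ in $L^1(Q_n)$ and a term bounded by
$$C(1+|Lx|)\,1\{K'\le|x|\le K'+1,\ \xi\operatorname{sgn}x\le K+1\}.$$

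The integral of this last expression vanishes as $n\to\infty$ and then $K'\to\infty$. To see this, apply Lemma 9. Given a large $x$, the event has $Q$-probability at most $\exp(-(\alpha|x|-K-1)^2/2\bar\alpha^2)$, or zero if $\bar\alpha=0$. The variable $Lx=Y_1$ is Gaussian with mean $O(|x|)$. Since $\alpha>\bar\alpha$, Hölder's inequality gives a bound that beats the density $e^{x^2/2}$.

By (13), $\int\Psi'(\xi)^2dQ\le1/(z_K\sqrt{2\pi})$. Also $z_K\to\sqrt{2\pi}$. The capacity bound follows.

*The flux.* Since $\|Lh\|_\infty\to0$, reversibility and (G3) give
$$\int_{\Omega_-}Lh\,dQ_n=-\int_{\Omega_+}Lh\,dQ_n=-\int hLu\,dQ_n+o(1).$$
By (13), the $\zeta$-term contributes at most $C(K+1)e_p$ in the limit.

In the $\omega_K'$-term, replace $h$ by $h_{\operatorname{sgn}\xi}$. By Proposition 12 and (13), the two differ by at most $2\delta$ outside a set of limiting mass at most $2C_\delta+\bar\alpha$. The weight $|\omega_K'(\xi)|e^{-\xi^2/2}$ is at most $Ce^{-K^2/2}$, and its $Q$-integral is $2/\sqrt{2\pi}$. So the replacement costs at most
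$$C\delta+C(C_\delta+\bar\alpha)e^{-K^2/2}.$$

After the replacement, as $n\to\infty$ and then $K'\to\infty$, this term contributes
$$-\frac{\kappa_p}{z_K\sqrt{2\pi}}\int h_{\operatorname{sgn}s}\,\omega_K'(s)\,ds+o(1)=\frac{\kappa_p(h_+-h_-)}{z_K\sqrt{2\pi}}+o(1).$$
Now let $p\to p_*$, then $K\to\infty$, then $\delta\to0$. We obtain
$$\int_{\Omega_-}Lh\,dQ_n=\frac\kappa{2\pi}(h_+-h_-)+o(1).$$
Multiplying by $Z_*/Z_\pm$ proves the proposition. ∎

## 8. Proofs of the theorems

### Proof of Theorem 1

By (G2), $r=e^{-n\Delta+o(n)}$. If $B>0$, then $r_-/r\to1$. If $B=0$, spin-flip symmetry gives $r_-/r\to1/2$.

**Relaxation time.** Testing with $1_{\Omega_+}$ shows that the spectral gap $\lambda$ is at most $e^{-n\Delta+o(n)}$.

As usual for monotone chains, $\lambda$ has an increasing eigenfunction. Indeed, increasing functions span all functions. So some increasing $g$ of mean zero has a nonzero projection on the eigenspace, and this projection is $\lim_te^{\lambda t}P_tg$.

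Rescale this eigenfunction affinely to a function $h$ with $h_-=0$ and $h_+=1$. Then $Lh=-\lambda(h-\mu h)$, so $h$ is admissible. Lemma 8 and Proposition 13 give
$$\lambda(1+o(1))=\mu_-(Lh)-\mu_+(Lh)=r(1+o(1)).$$
Thus $t_{\rm rel}\sim1/r$.

**Transition probabilities.** Fix $m'\in(m_-,m_+)$ and let $g=1_{m>m'}$. Write $P_t$ as a Poisson$(nt)$ mixture of powers of a Markov kernel. Differentiating the Poisson weights gives $\|LP_tg\|_\infty\le\sqrt{n/t}$. So $P_tg$ is admissible, uniformly in $t\ge t_0$.

Put $v_\pm(t)=\mu_\pm(P_tg)$. For $t\ge t_0$, Lemma 8 and Proposition 13 give
$$v_-'=r_-(v_+-v_-+o(1)),\qquad v_+'=-r_+(v_+-v_-+o(1)).$$
By (5), $v_-(t_0)\to0$ and $v_+(t_0)\to1$. Also $rt_0\to0$. Solve these equations and apply Lemma 8 again. Locally uniformly in $s>0$,
$$P\big(m(X^-_{s/r})>m'\big)=\frac{r_-}r(1-e^{-s})+o(1),\qquad P\big(m(X^+_{s/r})\le m'\big)=\frac{r_+}r(1-e^{-s})+o(1).\tag{14}$$

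**Mixing.** By (14), the laws of $X^+_{s/r}$ and $X^-_{s/r}$ are at distance at least $e^{-s}-o(1)$.

For the upper bound, fix a small $\eta$ with $2C_0\eta<\Delta/2$. Use $m'=m_+-\eta$ in the first part of (14) and $m'=m_-+\eta$ in the second. The two events are disjoint. Together with (6), this gives
$$P\big(m(X^+_{s/r})-m(X^-_{s/r})>2\eta\big)\le e^{-s}+o(1).$$
Average Lemma 7 over the integers in $[s/r-t_0,s/r]$. We obtain $P(X^+_{s/r}\ne X^-_{s/r})\le e^{-s}+o(1)$.

Every other chain lies between $X^-$ and $X^+$, so the first claim of part 3 follows. If $B>0$, then $\mu(m>m')\to1$. In that case (14) shows that the worst-case distance from $\mu$ also tends to $e^{-s}$.

**Hitting time.** By monotonicity, the Markov property and (14), for every $j\in\mathbb N$,
$$P(\tau>js/r)\le\Big(1-\frac{r_-}r(1-e^{-s})+o(1)\Big)^j,$$
where the $o(1)$ does not depend on $j$. So $r_-\tau$ is uniformly integrable. Letting $s\to0$ shows that each of its subsequential limits is stochastically dominated by $\operatorname{Exp}(1)$.

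For the converse, we use the hitting time formula [BH, Corollary 7.11], as in [BHMPS]. From the last-exit biased distribution on $\{m\le m_2\}$, the mean hitting time of $\{m>m_1\}$ equals the $\mu$-mean of the equilibrium potential divided by $\operatorname{cap}$. By monotonicity, all-minus maximizes the mean hitting time. So (G2) and Proposition 13 give
$$T_n\ge\frac{\mu(m\le m_2)}{\operatorname{cap}}\ge\frac{1-o(1)}{r_-}.$$
A law dominated by $\operatorname{Exp}(1)$ with mean at least $1$ equals $\operatorname{Exp}(1)$. Hence $r_-\tau\Rightarrow\operatorname{Exp}(1)$ and
$$T_n\sim\frac1{r_-}=\frac{2\pi}\kappa\,\frac{Z_-}{Z_*}.$$

These statements hold along every good sequence, and therefore in probability. The limit law follows from (4). ∎

### Proof of Theorem 2

The times $t_{\rm mix}$ and $t_{\rm rel}$ differ by a factor of at most $O(n)$. So the case $b\theta^2<1$ follows from Theorem 1.

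Changing $\beta$ by $\delta$ changes all weights and rates by factors $e^{O(|\delta|n)}$. By comparison of Dirichlet forms and variances, it changes $n^{-1}\log t_{\rm rel}$ by $O(|\delta|)$. Since $\Delta$ is continuous in $\beta$, the case $b\theta^2=1$ follows.

Now let $b\theta^2>1$. We use a spectral test for local statistics, in the spirit of [BMR]. Fix $j$ with $C_d\,j\,b^{-j/2}<\theta^j/2$, and fix $v\in\mathbb T$ with $|v|=j$.

Given $\sigma$, let $f$ assign to each directed edge the spin at its tail. The spectral bound in (G1) does not involve $\beta$. It shows that, with high probability, *every* $\sigma$ with $|m(\sigma)|\le2/n$ satisfies
$$\pi_\sigma(\sigma_o\sigma_v)=b^{-j}\langle f,\mathsf N^jf\rangle<\theta^j/2 .$$
On the other hand, $\nu_0(\sigma_o\sigma_v)=\theta^j$. So the empirical measures of all these configurations lie outside a fixed neighbourhood of $\nu_0$. By Lemma 3 and Markov's inequality, their total weight is at most $e^{n(\phi(0)-c)}$ with high probability.

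By [DM], $n^{-1}\log Z\to\phi(m_+)$ for every $\beta$. By symmetry, $1_{m>0}$ has variance $1/4-o(1)$. Its Dirichlet form is at most $n\,\mu(|m|\le2/n)\le e^{-n(\Delta+c)+o(n)}$. This gives the bound on $t_{\rm mix}$, after decreasing $c$. ∎
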